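\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\owe}{\mathcal{O}}
\newcommand{\taut}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ghilb}{G\text{-}\mathrm{Hilb}}
\newcommand{\GExt}{G\text{-}\mathrm{Ext}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}

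\title{$G$-Hilb in every dimension and roots of the McKay quiver in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite Abelian subgroup $G\subset\SL(n,\C)$, we prove that the universal $G$-cluster induces an equivalence of derived categories whenever the normalised main component of $\ghilb$ is a crepant resolution of $\C^n/G$. No bound on the dimension of the fibre product is needed. For an arbitrary finite subgroup of $\SL(3,\C)$, we introduce roots of the McKay quiver and prove that the class of a $G$-sheaf that is semistable in its own attractor chamber is proportional to a root. This gives a form of the attractor conjecture for every $\C^3/G$. Klein's group shows that the usual form of the conjecture does not extend to non-Abelian groups. Both theorems follow from estimates for weights at torus-fixed points.
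\end{abstract}

\section{Introduction}

Let $G\subset\SL(n,\C)$ be a finite subgroup, and set $V=\C^n$ and $X=V/G$. The free orbits are dense in one irreducible component of the scheme $\ghilb$ of $G$-clusters. Write $Y$ for the normalisation of this component and $\tau\colon Y\to X$ for the natural projective morphism. The universal cluster defines a functor $\Phi\colon D(Y)\to D^G(V)$ between bounded derived categories. Bridgeland, King and Reid~\cite{BKR} proved that if $\dim Y\times_XY\le n+1$, then $\tau$ is a crepant resolution and $\Phi$ is an equivalence. Their bound always holds for $n\le3$. Their method underlies the theorem of Craw and Ishii~\cite{CI}, extended to non-Abelian groups by Yamagishi~\cite{Ya}, that every projective crepant resolution of $\C^3/G$ is a moduli space of $G$-constellations.

For $n\ge4$ the bound fails as soon as $\tau$ contracts a divisor to a point. Nevertheless $\ghilb$ may be a crepant resolution, as happens for $\frac1n(1,\dots,1)$ and for the groups of Sebestean~\cite{Se}. Reid~\cite{Re} conjectured that the tautological bundles then give a McKay correspondence, and in particular a basis of $K$-theory. Our first result establishes the derived form of this statement for Abelian groups.

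\begin{theorem}\label{thm:hilb}
Let $G\subset\SL(n,\C)$ be a finite Abelian subgroup, and suppose that $\tau\colon Y\to X$ is a crepant resolution. Then the tautological bundle on $Y$ is a tilting bundle and $\Phi\colon D(Y)\to D^G(V)$ is an equivalence. Moreover, $Y$ is isomorphic as a scheme to a connected component of $\ghilb$.
\end{theorem}

For Abelian $G$, Kawamata~\cite{Ka} constructed an equivalence between these categories by factorising a birational map into elementary toric steps. That construction does not identify the equivalence with $\Phi$, nor does it produce a tilting bundle. Logvinenko~\cite{Lo} gave a criterion for a family of $G$-constellations to induce an equivalence, but in higher dimensions it requires the vanishing of Ext groups as an input.

Our second result concerns the walls in the space of stability parameters. For $n=2$ these are the root hyperplanes of the McKay graph, by Kronheimer~\cite{Kr}. For $n=3$, the description in \cite{CI} uses the curves and divisors of the moduli space instead. The new feature is that the Euler form
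\[
\chi(d,e)=\langle d,(V^*-V)\,e\rangle
\]
on the representation ring $R(G)$ is skew-symmetric. Two stable sheaves of the same slope with $\chi\ne0$ admit an extension, so walls that meet give rise to further walls. Kontsevich and Soibelman~\cite{KS} showed that this process is governed by initial data, found for each class $d$ near the parameter $\chi(d,-)$; see also Bridgeland~\cite{Br}. We show that the initial data are supported on roots.

Consider the quadratic form $q(d)=3\langle d,d\rangle-\langle d,Vd\rangle$. It is positive semidefinite, and its radical is spanned by the regular representation. We call a class $d>0$ a \emph{root} if either
\begin{itemize}
\item $q(d)\le3$; or
\item $d=\Ind_H^G\alpha$, where $H\subset\SL(2,\C)$ is the stabiliser of a nonzero vector and $\alpha$ is a positive root of the affine Dynkin diagram of $H$.
\end{itemize}
An \emph{attractor parameter} for $d$ is a small generic perturbation of $\chi(d,-)$ in the hyperplane $d^\perp$ (see Definition~\ref{def:attractor}).

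\begin{theorem}\label{thm:roots}
Let $G\subset\SL(3,\C)$ be any finite subgroup. If there is a $\theta$-semistable $G$-sheaf of class $d$ for an attractor parameter $\theta$, then $d$ is proportional to a root. Moreover, the classes $d\notin\ker\chi$ with this property lie on finitely many rays.
\end{theorem}

Consequently the Donaldson--Thomas invariants of all classes outside $\ker\chi$, in every GIT chamber, are determined by the attractor invariants along finitely many rays (Corollary~\ref{cor:DT}). The attractor conjecture of Beaujard, Manschot and Pioline~\cite{BMP} and Mozgovoy and Pioline~\cite{MP} concerns local del Pezzo surfaces and toric threefolds. It predicts that only the simple classes and the classes in $\ker\chi$ contribute. Bousseau, Descombes, Le Floch and Pioline~\cite{BDLP} proved it for $\frac13(1,1,1)$. Example~\ref{ex:klein} shows that other roots can contribute when $G$ is not Abelian.

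We now outline the proofs. In both, an inequality between weights at a fixed point takes the place of a dimension count. For Theorem~\ref{thm:hilb}, the first step is to bound the exponent of $x_i$ in the monomial basis of a torus-fixed cluster in terms of the tangent weights of $Y$ at that point (Proposition~\ref{prop:window}). This is a window condition of the kind used by Teleman~\cite{Te} and Halpern-Leistner~\cite{HL}. As in \cite[\S10]{CI}, crepancy enters through the fact that $x_1\cdots x_n$ vanishes to order one along each toric divisor. The second step is to compute the cohomology of each character by shelling the fan from a vertex of the junior simplex, choosing the vertex according to the character. In dimension three, related acyclicity arguments appear in \v{S}penko and Van den Bergh~\cite{SV}.

For Theorem~\ref{thm:roots}, we let $\C^*$ scale $V$ and choose a fixed point of the moduli space that attracts no other point. Krull's theorem then bounds the deformations of high weight by the obstructions of high weight, and Serre duality converts these bounds into the inequality of Proposition~\ref{prop:inequality}. The idea of comparing an expected dimension with a semidefinite form comes from \cite{BMP,BDLP}, and attracting sets were used in this context by Descombes~\cite{De}. Our argument needs neither a cut of the quiver nor smoothness of the moduli space.

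The results have the following limits.
\begin{itemize}
\item They do not settle the derived McKay conjecture for arbitrary $G$. The proof of Theorem~\ref{thm:hilb} rescales each coordinate separately, so it requires $G$ to be Abelian.
\item Theorem~\ref{thm:roots} gives a necessary condition. We do not claim that every root occurs, and we do not compute the attractor invariants in general.
\end{itemize}

\noindent\textbf{Conventions} A \emph{$G$-sheaf} is a $G$-equivariant coherent sheaf of finite length on $V$. We identify it with its space of sections, and its \emph{class} is the class of that space in $R(G)$. We write $\langle d,e\rangle=\dim\Hom_G(d,e)$ for representations, and extend bilinearly. Both $R(G)$ and $\Z^n$ are ordered coefficientwise.

\section{Moduli of $G$-sheaves}

This section collects the standard facts that we need. Here $G\subset\SL(n,\C)$ is any finite subgroup.

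\subsection{Stability and the scaling action}\label{sec:moduli}

Let $E$ be a representation of class $d$. A structure of $G$-sheaf on $E$ is an element $B\in\Hom_G(E,V\otimes E)$ with $B\wedge B=0$. Let $\theta\in\Hom(R(G),\Q)$ satisfy $\theta(d)=0$. The sheaf is \emph{$\theta$-semistable} if $\theta(F)\ge0$ for every $G$-subsheaf $F$, and \emph{$\theta$-stable} if the inequality is strict for $0\ne F\ne E$. Every endomorphism of a stable sheaf is a scalar.

King~\cite{Ki} constructed the moduli space $\M_\theta(d)$ of semistable sheaves as a GIT quotient by $\Aut_G(E)$. It is projective over the affine scheme $\M_0(d)$, whose closed points are the semisimple $G$-sheaves. The scaling $B\mapsto tB$ commutes with $\Aut_G(E)$. It therefore defines an action of $\C^*$ on $\M_\theta(d)$ that lifts to the ample line bundle given by GIT.

\subsection{The deformation complex}\label{sec:complex}

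The Koszul resolution shows that $\GExt^\bullet(E,E)$ is the cohomology of the differential graded algebra
\[
C^\bullet=(\wedge^\bullet V\otimes\End E)^G,\qquad \partial=[B,-].
\]
The trace and the isomorphism $\wedge^nV\cong\C$ give a perfect pairing $C^i\times C^{n-i}\to\C$, which induces Serre duality on cohomology. For $n=3$, the analogous complex for a pair of sheaves shows that the Euler form is the form $\chi$ of the introduction.

\subsection{The functor defined by the universal cluster}

A $G$-cluster is an invariant subscheme $Z\subset V$ for which $H^0(\owe_Z)$ is the regular representation. The scheme $\ghilb$ is one of the moduli spaces above, see \cite{IN} and \cite[\S2.3]{CI}, and its tangent space at $Z$ is $\GExt^1(\owe_Z,\owe_Z)$. The \emph{tautological bundle} $\taut$ is the direct image on $Y$ of the structure sheaf of the universal cluster. It is a quotient of $\owe_Y\otimes\C[V]$, and
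\[
\Phi(F)=\RR\Gamma(Y,\taut\otimes F),
\]
where $\C[V]$ and $G$ act through $\taut$.

\section{Torus-fixed $G$-clusters}\label{sec:clusters}

In this section and the next, $G$ and $Y$ satisfy the hypotheses of Theorem~\ref{thm:hilb}. We describe the tautological line bundles and bound the size of a torus-fixed cluster.

\subsection{The tautological line bundles}

Choose coordinates $x_1,\dots,x_n$ in which $G$ is diagonal. Let $M\subset\Z^n$ be the lattice of exponents of invariant Laurent monomials. It contains $\one=(1,\dots,1)$. Write $e_1,\dots,e_n$ for the standard basis of $\Z^n$ and also for the dual basis, and write $m\cdot v$ for the pairing.

The variety $Y$ is toric, and its fan $\Sigma$ is a nonsingular subdivision of the positive orthant. We identify each cone with its set of primitive generators, which we call its \emph{vertices}. Since $\tau$ is crepant,
\begin{equation}\label{eq:junior}
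\one\cdot v=1\quad\text{for every vertex }v.
\end{equation}

For $a\in\Z^n$, let $\taut_a$ be the summand of $\taut$ on which $G$ acts as it does on $x^a$. It depends only on $a$ modulo $M$. It is the invertible subsheaf of $x^a\C(Y)$ generated by the monomials $x^{a-m}$ with $m\in M$ and $m\le a$.

Let $\sigma\in\Sigma$ be a maximal cone. One of these monomials, say $x^{a-m_\sigma(a)}$, generates $\taut_a$ at the fixed point of the chart $U_\sigma$. Its zero locus is closed and torus-invariant, so it generates $\taut_a$ on the whole chart. Hence the function
\[
f_a(v)=\max\{\,m\cdot v\mid m\in M,\ m\le a\,\}
\]
agrees on $\sigma$ with the linear function $m_\sigma(a)$. If $D_v$ denotes the toric divisor of a vertex $v$, then
\begin{equation}\label{eq:taut}
\taut_a=x^a\,\owe_Y\Big(\sum_v f_a(v)D_v\Big).
\end{equation}
It is clear from the definition that
\begin{equation}\label{eq:rules}
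f_0=0,\qquad f_{a+m}(v)=f_a(v)+m\cdot v\ \ (m\in M),\qquad a\le b\implies f_a\le f_b.
\end{equation}

\subsection{A bound for the exponents}

The exponents $a-m_\sigma(a)$ form the set
\[
\Gamma_\sigma=\{\,a\in\Z^n\mid a\ge0,\ m_\sigma(a)=0\,\},
\]
which is the $G$-graph of $\sigma$ in the sense of Nakamura~\cite{Na}. It contains exactly one element of each coset of $M$. By \eqref{eq:rules}, if $a\in\Gamma_\sigma$ and $0\le a'\le a$, then $a'\in\Gamma_\sigma$.

Fix an index $i$ and write $e_i=\sum_{v\in\sigma}c_vv$. Then $\sum c_v=1$ by \eqref{eq:junior}, so we may put
\begin{equation}\label{eq:width}
w_i(\sigma)=\sum_{c_v<0}|c_v|=\sum_{c_v>0}c_v-1.
\end{equation}

\begin{proposition}\label{prop:window}
Every $a\in\Gamma_\sigma$ satisfies $0\le a_i\le w_i(\sigma)$.
\end{proposition}

\begin{proof}
Let $r$ be the least positive integer with $re_i\notin\Gamma_\sigma$. Every $a\in\Gamma_\sigma$ has $a_i\le r-1$, so it suffices to prove $r\le w_i(\sigma)+1$. Put $m=m_\sigma(re_i)$, which is nonzero.

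We first show that $m_i=r$. The vector $re_i-m$ lies in $\Gamma_\sigma$. If its $i$th coordinate were positive, then $(r-1)e_i-m$ would also lie in $\Gamma_\sigma$. This is impossible, because $(r-1)e_i$ is a different element of $\Gamma_\sigma$ in the same coset.

Next, we have $0\le re_i\le(r-1)e_i+\one$, and $f_{(r-1)e_i}$ vanishes on $\sigma$. Thus \eqref{eq:junior} and \eqref{eq:rules} give
\[
0\le m\cdot v=f_{re_i}(v)\le1\quad\text{for every vertex }v\in\sigma.
\]
Therefore
\[
r=m\cdot e_i=\sum_{v\in\sigma}c_v\,(m\cdot v)\le\sum_{c_v>0}c_v=w_i(\sigma)+1.\qedhere
\]
\end{proof}

\begin{example}
Take $n=3$ and a chart with coordinates
\[
x^{d-i}/y^{b+i}z^i,\qquad y^{e-j}/z^jx^{a+j},\qquad z^{f-k}/x^ky^{c+k},
\]
as in \cite[\S9.1]{CI}. The coefficients $c_v$ of $e_1$ are the exponents of $x$ in these coordinates, so $w_1(\sigma)=d-i-1$. The proposition says that $x^{d-i}$ lies in the ideal of the fixed cluster.
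\end{example}

\section{The derived equivalence}

This section proves Theorem~\ref{thm:hilb}. The main point is the vanishing of the higher Ext groups between tautological line bundles.

\subsection{Shelling the fan}

Regard $\Sigma$ as a simplicial complex that includes the empty face. For a set $S$ of vertices, let $\Sigma_S$ be the subcomplex of faces contained in $S$. We call $\Sigma_S$ \emph{acyclic} if its reduced homology vanishes in every degree, including degree $-1$.

Let $\xi$ be an interior point of the positive orthant that lies on no hyperplane spanned by vertices. For a maximal cone $\sigma$, let $\sigma^-\subset\sigma$ be the set of vertices that have negative coefficient when $\xi$ is written in the basis $\sigma$. The next lemma is a form of the line shelling of Bruggesser and Mani~\cite{BM}.

\begin{lemma}\label{lem:shelling}
If $\sigma\cap S\ne\sigma^-$ for every maximal cone $\sigma$, then $\Sigma_S$ is acyclic.
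\end{lemma}

\begin{proof}
Since $\tau$ is projective, there are linear functions $\psi_\sigma$, indexed by the maximal cones, that agree on common faces and satisfy $\psi_\sigma>\psi_{\sigma'}$ in the interior of $\sigma$ for all $\sigma'\ne\sigma$. List the maximal cones as $\sigma_1,\sigma_2,\dots$ so that $\psi_{\sigma_k}(\xi)$ is nonincreasing.

Let $\gamma$ be a face and $p$ the sum of its vertices. For all small $\varepsilon>0$, the point $p+\varepsilon\xi$ lies in the interior of a single maximal cone $\sigma$. Comparing coefficients shows that this cone is characterised by $\sigma^-\subset\gamma\subset\sigma$. If $\sigma'$ is another maximal cone containing $\gamma$, then $\psi_\sigma(p)=\psi_{\sigma'}(p)$, and hence $\psi_\sigma(\xi)>\psi_{\sigma'}(\xi)$. Thus $\sigma$ is the first cone in the list that contains $\gamma$.

Filter the augmented chain complex of $\Sigma_S$ by the faces contained in one of $\sigma_1,\dots,\sigma_k$. The $k$th quotient has a basis consisting of the faces $\gamma$ with $\sigma_k^-\subset\gamma\subset\sigma_k\cap S$. It is zero if $\sigma_k^-\not\subset S$. Otherwise it is a shift of the augmented chain complex of the simplex with vertex set $(\sigma_k\cap S)\setminus\sigma_k^-$. This set is nonempty by hypothesis, so the quotient is exact.
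\end{proof}

\subsection{Cohomology of the tautological bundles}

\begin{proposition}\label{prop:vanishing}
For all $a,b\in\Z^n$ we have $\Ext^p(\taut_a,\taut_b)=0$ for $p>0$. The space $\Hom(\taut_a,\taut_b)$ has a basis consisting of the monomials $x^c$ with $c\ge0$ and $c\equiv b-a \pmod M$.
\end{proposition}

\begin{proof}
The torus action grades these groups by the exponents $c\in b-a+M$. Since $b$ may be changed by any element of $M$, it is enough to compute the part of degree $b-a$. By \eqref{eq:taut} and the formula for the cohomology of a toric divisor \cite[Theorem~9.1.3]{CLS}, this part of $\Ext^p$ is
\[
\widetilde H^{p-1}(\Sigma_S,\C),\qquad\text{where } S=\{\,v\mid f_b(v)<f_a(v)\,\}.
\]
If $a\le b$, then $S$ is empty by \eqref{eq:rules}, and we obtain only the homomorphism $x^{b-a}$.

Otherwise $a_i\ge b_i+1$ for some $i$, and we must prove that $\Sigma_S$ is acyclic. Choose $\xi$ so close to $e_i$ that, in every maximal cone, each nonzero coefficient of $e_i$ has the same sign as the corresponding coefficient of $\xi$. Suppose that $\sigma\cap S=\sigma^-$ for some $\sigma$, and write $e_i=\sum_{v\in\sigma}c_vv$. The integer $f_b(v)-f_a(v)$ is at most $-1$ when $c_v<0$, and is nonnegative when $c_v>0$. Hence
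\[
\big(m_\sigma(b)-m_\sigma(a)\big)\cdot e_i=\sum_{v\in\sigma}c_v\big(f_b(v)-f_a(v)\big)\ge w_i(\sigma).
\]
The vectors $a'=a-m_\sigma(a)$ and $b'=b-m_\sigma(b)$ lie in $\Gamma_\sigma$ and satisfy
\[
a'_i-b'_i\ge(a_i-b_i)+w_i(\sigma)\ge w_i(\sigma)+1.
\]
This contradicts Proposition~\ref{prop:window}. There is therefore no such cone, and Lemma~\ref{lem:shelling} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hilb}}

The rest of the argument is standard; compare \cite{BKR}. Let $\mathcal T\subset D(Y)$ be the triangulated subcategory generated by the bundles $\taut_a^\vee$. By Proposition~\ref{prop:vanishing}, the objects $\Phi(\taut_a^\vee)$ are the sheaves $\rho\otimes\owe_V$, one for each character $\rho$ of $G$. The map
\[
\Hom^\bullet(F',F)\longrightarrow\Hom^\bullet(\Phi F',\Phi F)
\]
is bijective when $F'=\taut_a^\vee$, since it identifies both sides with $H^\bullet(Y,\taut_a\otimes F)$. It is therefore bijective for all $F'\in\mathcal T$ and $F\in D(Y)$. Equivariant coherent sheaves on $V$ have finite resolutions by sums of the $\rho\otimes\owe_V$, so $\Phi$ restricts to an equivalence $\mathcal T\to D^G(V)$. It follows that every $F\in D(Y)$ lies in a triangle $F'\to F\to F''$ with $F'\in\mathcal T$ and $\Phi(F'')=0$.

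Since $\tau^!\owe_X\cong\owe_Y$, Grothendieck duality gives
\[
\RR\Hom(F'',\taut_a^\vee)\cong\RR\Hom\big(\RR\tau_*(\taut_a\otimes F''),\owe_X\big)=0.
\]
Thus $\mathcal T$ and $\ker\Phi$ are orthogonal in both directions, and the triangle splits. A skyscraper sheaf $\owe_y$ is indecomposable and is not killed by $\Phi$, so it lies in $\mathcal T$. An object of $\ker\Phi$ is then orthogonal to every $\owe_y$, and hence is zero. This proves that $\Phi$ is an equivalence, and that $\taut^\vee$ and $\taut$ are tilting bundles.

Finally, $\Phi(\owe_y)$ is the structure sheaf of the cluster defined by $y$, so the proper morphism $Y\to\ghilb$ is injective. Its derivative is the map that $\Phi$ induces on $\Ext^1(\owe_y,\owe_y)$, which is an isomorphism. The completed local ring of $\ghilb$ at the image of $y$ therefore has embedding dimension $n$ and surjects onto a power series ring in $n$ variables. It must equal that ring. Hence $Y\to\ghilb$ is an open and closed immersion.\qed

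\section{Graded $G$-sheaves in dimension three}

From now on $G\subset\SL(3,\C)$ is an arbitrary finite subgroup. This section proves an inequality that holds at an extremal fixed point of any projective moduli space of stable $G$-sheaves.

\subsection{Weights of the deformation complex}

Suppose that a stable $G$-sheaf $(E,B)$ is fixed by the scaling action. The pairs $(t,g)\in\C^*\times\Aut_G(E)$ with $gBg^{-1}=tB$ form an extension of $\C^*$ by the scalars. This group is a torus and the extension splits, say by $t\mapsto g(t)$. The weight spaces of $g(t)$ give a grading
\[
E=\bigoplus_{k\in\Z}E_k,\qquad B(E_k)\subset V\otimes E_{k+1}.
\]
In particular, each $E_{\ge k}=\bigoplus_{l\ge k}E_l$ is a $G$-subsheaf.

Define the part of \emph{weight} $j$ in the complex of \S\ref{sec:complex} by
\[
C^i_j=\bigoplus_k\Hom_G(E_k,\wedge^iV\otimes E_{k+i-j}).
\]
Weights add under multiplication. The element $B$ has weight zero, so $\partial$ preserves weights. The pairing makes $C^i_j$ dual to $C^{3-i}_{3-j}$. Write $H^i_j$ for the cohomology and $h_j=\dim H^1_j$. Then $\dim H^2_j=h_{3-j}$, while $H^0$ and $H^3$ are lines of weights $0$ and $3$.

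\begin{lemma}\label{lem:index}
If $E$ has class $d$, then
\[
q(d)+2\sum_{k\in\Z}\chi(d,E_{\ge k})=3+\sum_j(2j-3)h_j.
\]
\end{lemma}

\begin{proof}
The sum on the left is finite because $\chi(d,d)=0$. Put $P(t)=\sum_{i,j}(-1)^i\dim C^i_j\,t^j$. Passing to cohomology gives
\[
P(t)=1-t^3-\sum_jh_j(t^j-t^{3-j}),
\]
so the right hand side of the lemma is $-P'(1)$. On the other hand, duality for $C^\bullet$ gives
\[
-P'(1)=\sum_j(3-2j)\dim C^0_j+\sum_j(2j-3)\dim C^1_j.
\]
The first sum is $3\langle d,d\rangle$, since $\dim C^0_j=\dim C^0_{-j}$. The second is
\[
\sum_{k,l}(2k-2l-1)\langle E_k,VE_l\rangle
=-\langle d,Vd\rangle+2\sum_kk\,\chi(d,E_k).
\]
Summation by parts gives $\sum_kk\,\chi(d,E_k)=\sum_k\chi(d,E_{\ge k})$.
\end{proof}

\subsection{Deformations of positive weight}

For $r\ge1$, set
\[
\Delta_r=\dim H^1_{\ge r}-\dim H^2_{\ge r}=\sum_{j\ge r}(h_j-h_{3-j}).
\]
We apply Kuranishi's method to the part of the complex of weight at least $r$.

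\begin{lemma}\label{lem:krull}
If $\Delta_r>0$ for some $r\ge1$, then there is a stable $G$-sheaf $E'\not\cong E$ such that $\lim_{t\to0}t\cdot[E']=[E]$.
\end{lemma}

\begin{proof}
Choose splittings compatible with the weights,
\[
C^1=\partial C^0\oplus H^1\oplus K^1,\qquad C^2=\partial K^1\oplus H^2\oplus K^2,
\]
where $\partial$ vanishes on $H^1,H^2$ and is injective on $K^1,K^2$. For $\beta\in(H^1\oplus K^1)_{\ge r}$, put
\[
\kappa=(B+\beta)\wedge(B+\beta)=\partial\beta+\beta\wedge\beta\in C^2_{\ge r}.
\]
The condition $\kappa\in K^2$ consists of $\dim(K^1\oplus H^2)_{\ge r}$ polynomial equations in $\dim(H^1\oplus K^1)_{\ge r}$ unknowns, and $\beta=0$ is a solution. Since $\Delta_r>0$, Krull's theorem provides a solution $\beta\ne0$.

We claim that $\kappa=0$ for this solution. The identity $[B+\beta,\kappa]=0$ reads $\partial\kappa=-[\beta,\kappa]$. All weights of $\beta$ are positive, so $\partial$ kills the component of $\kappa$ of lowest weight. Since $\partial$ is injective on $K^2$, the claim follows. Thus $B+\beta$ defines a $G$-sheaf $E'$. Conjugation by $g(t)^{-1}$ carries $t(B+\beta)$ to $B+\sum_jt^j\beta_j$, where $\beta_j$ is the component of weight $j$. Stability is open and invariant under scaling, so $E'$ is stable and has the required limit.

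Suppose that $E'\cong E$. Then $u(B+\beta)=Bu$ for an invertible $u\in C^0$, that is,
\[
\partial u=u\beta.
\]
The component of $u$ of lowest weight is killed by $\partial$, so it is a nonzero scalar. We may therefore assume that $u-1$ has only positive weights. The component of $u\beta$ of lowest weight is then that of $\beta$. It is nonzero and lies in both $\partial C^0$ and $H^1\oplus K^1$, a contradiction.
\end{proof}

\subsection{The inequality at an extremal fixed point}

\begin{proposition}\label{prop:inequality}
Suppose that $\M_\theta(d)$ is nonempty, and that every $\theta$-semistable $G$-sheaf of class $d$ is stable and supported at the origin. Then one of these sheaves $E$ is graded and satisfies
\[
q(d)+2\sum_k\chi(d,E_{\ge k})\le3.
\]
\end{proposition}

\begin{proof}
All of these sheaves have the same semisimplification, so the reduced moduli space is projective. By \S\ref{sec:moduli} it embeds equivariantly in the projective space of lines in a representation of $\C^*$. Choose a fixed point $[E]$ whose line has the largest possible weight. For any point that is not fixed, the limit as $t\to\infty$ has strictly larger weight than the limit as $t\to0$. Hence no point other than $[E]$ tends to $[E]$ as $t\to0$.

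Lemma~\ref{lem:krull} now gives $\Delta_r\le0$ for all $r\ge1$. Pairing the weights $j$ and $3-j$, we obtain
\[
\sum_j(2j-3)h_j=\sum_{j\ge2}(2j-3)(h_j-h_{3-j})=\Delta_2+2\sum_{r\ge3}\Delta_r\le0.
\]
The result follows from Lemma~\ref{lem:index}.
\end{proof}

\section{Roots and attractor chambers}

In this section we prove Theorem~\ref{thm:roots} and apply it to wall crossing.

\subsection{The two kinds of root}

In terms of characters,
\[
q(d)=\frac1{|G|}\sum_{g\in G}|d(g)|^2\,\big(3-\operatorname{Re}\operatorname{tr}g\big).
\]
Thus $q\ge0$, with equality only on multiples of the regular representation. In particular, for each irreducible representation $\rho$, the form $q$ is positive definite on the hyperplane where the multiplicity of $\rho$ vanishes. It follows that the set
\[
\mathcal S=\{\,d>0\mid q(d)\le3\text{ and some }\rho\text{ has multiplicity at most }1\text{ in }d\,\}
\]
is finite.

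If $H$ is the stabiliser of a nonzero vector $x$, then $V=\C x\oplus W$ with $H\subset\SL(W)$. The positive roots of the affine diagram of $H$, real or imaginary, are the classes $\alpha>0$ in $R(H)$ with $2\langle\alpha,\alpha\rangle-\langle\alpha,W\alpha\rangle\le2$. We use the same definition when $H$ is trivial. Since $V$ is self-dual as a representation of $H$, every class induced from $H$ lies in $\ker\chi$.

\begin{lemma}\label{lem:induced}
The class of a stable $G$-sheaf that is not supported at the origin is an induced root.
\end{lemma}

\begin{proof}
The sheaf is indecomposable, so its support is a single orbit $G\cdot x$ with $x\ne0$. It is induced from an $H$-sheaf $F$ supported at $x$, and the endomorphisms of $F$ are scalars. The coordinate along $\C x$ is $H$-invariant, so it acts on $F$ as a scalar. Thus $F$ is an $H$-sheaf on the plane $x+W$. If $\alpha$ is its class, then Serre duality on this plane gives
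\[
2\langle\alpha,\alpha\rangle-\langle\alpha,W\alpha\rangle=2-\dim H\text{-}\mathrm{Ext}^1_{x+W}(F,F)\le2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:roots}}

\begin{definition}\label{def:attractor}
A parameter $\theta$ with $\theta(d)=0$ is \emph{generic for $d$} if $\theta(e)\ne0$ for every class $0<e<d$ that is not proportional to $d$. It is an \emph{attractor parameter} for $d$ if, in addition, $\theta(e)$ has the same sign as $\chi(d,e)$ for every class $0<e<d$ with $\chi(d,e)\ne0$.
\end{definition}

Let $d$ and $\theta$ be as in the theorem. Then $\theta$ is also an attractor parameter for every smaller class on the ray through $d$. We may therefore assume that $d$ is the smallest class on its ray that admits a $\theta$-semistable sheaf. Every such sheaf is then stable. Indeed, a nonzero proper subsheaf on which $\theta$ vanishes would be semistable, and its class would lie on the same ray.

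If one of these sheaves is not supported at the origin, then Lemma~\ref{lem:induced} shows that $d$ is an induced root, and $d\in\ker\chi$. Otherwise, let $E$ be the graded sheaf given by Proposition~\ref{prop:inequality}. A nonzero proper subsheaf has $\theta>0$, so Definition~\ref{def:attractor} gives
\begin{equation}\label{eq:self}
\chi(d,F)\ge0\quad\text{for every $G$-subsheaf }F\subset E.
\end{equation}
The integers $s_k=\chi(d,E_{\ge k})$ are therefore nonnegative, and $q(d)+2\sum_ks_k\le3$. In particular $q(d)\le3$, so $d$ is a root.

It remains to show that $d\in\mathcal S$ when $d\notin\ker\chi$. Since $q\ge0$, we have $\sum_ks_k\le1$. For any subrepresentation $U\subset E_k$, the space $U\oplus E_{\ge k+1}$ is a subsheaf. Take $U$ to be the sum of the irreducible summands $\rho\subset E_k$ with $\chi(d,\rho)\le0$. Then \eqref{eq:self} gives
\[
\sum_{\chi(d,\rho)>0}\langle E_k,\rho\rangle\,\chi(d,\rho)\le s_k.
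\]
Summing over $k$ yields
\[
\sum_{\chi(d,\rho)>0}\langle d,\rho\rangle\,\chi(d,\rho)\le1.
\]
The functional $\chi(d,-)$ is nonzero and vanishes on the regular representation, so it is positive on some $\rho$. This $\rho$ has multiplicity at most $1$ in $d$. Hence $d$ lies in the finite set $\mathcal S$.\qed

\subsection{Consequences for wall crossing}

The first consequence is that a wall that is not defined by a root begins where two walls with smaller classes meet.

\begin{corollary}
Suppose that $d$ is not proportional to a root, that $\theta$ is generic for $d$, and that $\M_\theta(d)\ne\emptyset$. Put $\theta_t=\theta+t\chi(d,-)$. Then there are $t>0$ and a decomposition $d=d_1+d_2$ with $\chi(d_1,d_2)\ne0$ such that $d_1$ and $d_2$ are both classes of $\theta_t$-semistable $G$-sheaves.
\end{corollary}

\begin{proof}
Only finitely many sets of classes occur as the classes of the subsheaves of a sheaf of class $d$. Hence the values $t\ge0$ for which a $\theta_t$-semistable sheaf of class $d$ exists form a finite union of closed intervals with rational endpoints. For large $t$ the parameter $\theta_t$ is an attractor parameter, so Theorem~\ref{thm:roots} shows that there is a largest such value $t$.

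Let $E$ be $\theta_t$-semistable of class $d$. It is unstable for every larger value of $t$, so it has a subsheaf $F$ with $\theta_t(F)=0$ and $\chi(d,F)<0$. Genericity of $\theta$ forces $t>0$. The classes of $F$ and $E/F$ have the required properties.
\end{proof}

The algebra $\C[V]\rtimes G$ is Morita equivalent to the Jacobi algebra of the McKay quiver with a cubic potential \cite{Gi,BSW}. For $\theta$ generic for $d$, let $\bar\Omega^\theta_d$ be its rational Donaldson--Thomas invariant. This invariant vanishes if no class $0<d'\le d$ on the ray of $d$ admits a $\theta$-semistable sheaf. Its value at an attractor parameter is the \emph{attractor invariant} $\bar\Omega^*_d$. The flow tree formula of Arg\"uz and Bousseau~\cite{AB} has the form
\[
\bar\Omega^\theta_d=\sum_{d=d_1+\dots+d_r}F^\theta(d_1,\dots,d_r)\,\bar\Omega^*_{d_1}\cdots\bar\Omega^*_{d_r},
\]
with coefficients that depend only on $\theta$, $\chi$ and the $d_i$. For $r\ge2$ the coefficient is a sum over binary trees with leaves $d_i$. Each internal vertex contributes a factor that vanishes when the two classes joined there are $\chi$-orthogonal.

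\begin{corollary}\label{cor:DT}
For every finite subgroup $G\subset\SL(3,\C)$, the invariant $\bar\Omega^*_d$ vanishes unless $d$ is proportional to a root. For $d\notin\ker\chi$ and any $\theta$ generic for $d$, the invariant $\bar\Omega^\theta_d$ is determined by $\chi$, $\theta$ and the attractor invariants on the finitely many rays through $\mathcal S$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem~\ref{thm:roots}. For the second, a term with $r\ge2$ vanishes if some $d_i$ lies in $\ker\chi$. In every remaining nonzero term, each $d_i$ lies outside $\ker\chi$ and is therefore proportional to an element of $\mathcal S$.
\end{proof}

\begin{example}\label{ex:klein}
Let $G$ be Klein's simple group of order $168$. Its irreducible representations are $\rho_1$, $V$, $V^*$, $\rho_6$, $\rho_7$ and $\rho_8$, where the subscript is the dimension. The $\rho_k$ are self-dual, and
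\[
V\rho_7=\rho_6+\rho_7+\rho_8,\qquad V\rho_8=V+\rho_6+\rho_7+\rho_8.
\]
Thus $\rho_7\in\ker\chi$ and $\rho_8\notin\ker\chi$. The class $d=\rho_7+\rho_8$ has $q(d)=2$. It is neither simple nor in $\ker\chi$. Since $\chi(\rho_7,\rho_8)=0$, any $\theta$ with $\theta(\rho_8)=-\theta(\rho_7)>0$ is an attractor parameter for $d$.

The quiver on the two vertices $\rho_7,\rho_8$ has one loop at each vertex and one arrow in each direction. Stability requires the arrow from $\rho_7$ to $\rho_8$ to be nonzero, so the moduli space of the quiver without relations is $\C^3$. The potential is a function of weighted degree $3$ on this space, for the weights $(1,1,2)$. It has no linear term, so its critical locus $\M_\theta(d)$ contains the origin.

By Lemma~\ref{lem:induced}, every sheaf in $\M_\theta(d)$ is supported at the origin of $V$. The critical locus is therefore projective as well as affine, and by homogeneity it is a single point. Its Milnor number is $(3-1)(3-1)(\frac32-1)=2$. Hence the numerical attractor invariant of $d$ is $\pm2$, so the roots in Theorem~\ref{thm:roots} cannot be replaced by the simple classes and $\ker\chi$.
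\end{example}

\end{document}
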